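# List-Decodable Mean Estimation with Optimal Error in Sublinear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We are given $n\ge d/\alpha$ points in $\mathbb R^d$. An $\alpha$ fraction are drawn from a distribution with covariance at most $\sigma^2I$, and the rest are adversarial. We compute $(1+\varepsilon)/\alpha$ candidates, one of which is within the optimal distance $O(\sigma/\sqrt\alpha)$ of the mean, in time $\tilde O(d^2+d/\alpha)$ for any fixed $\varepsilon>0$. This is always $\tilde O(nd)$. Up to logarithms, it is smaller than the input size by a factor of at least $\min\{d,1/\alpha\}$, and we prove a matching lower bound. The best previous running time with optimal error was $\tilde O(nd/\alpha+\alpha^{-6})$. In Huber's contamination model our algorithm needs only $\tilde O(d+1/\alpha)$ samples.

## 1. Introduction

We use the model of Cherapanamjeri, Mohanty and Yau [CMY20]. A distribution on $\mathbb R^d$ has unknown mean $\mu$ and covariance at most $\sigma^2I$. From it, $\alpha n$ independent *inliers* are drawn, where $\alpha\le 1/2$ and $n\ge d/\alpha$. An adversary inspects them and adds $(1-\alpha)n$ arbitrary points. Given the resulting data set $X$ and the numbers $\alpha,\sigma$, we must output $O(1/\alpha)$ vectors, one of which is close to $\mu$. Error $\Omega(\sigma/\sqrt\alpha)$ is unavoidable [DKS18].

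### Previous results

| Reference | Error, up to a constant | Time |
|---|---|---|
| [CSV17] | $\sigma\sqrt{\log(1/\alpha)/\alpha}$ | polynomial |
| [KS17] | $\sigma/\sqrt\alpha$ | polynomial |
| [CMY20] | $\sigma/\sqrt\alpha$ | $\tilde O(nd\,\mathrm{poly}(1/\alpha))$ |
| [DKK20] | $\sigma\log(1/\alpha)/\sqrt\alpha$ | $\tilde O(n^2d/\alpha^2)$ |
| [DKKLT21] | $\sigma/\sqrt\alpha$ | $\tilde O(nd/\alpha+\alpha^{-6})$ |
| [DKKLT21] | $\sigma\sqrt{\log(1/\alpha)/\alpha}$ | $\tilde O(nd/\alpha)$ |
| [DKKLT22] | $\sigma\log(1/\alpha)/\sqrt\alpha$ | $O(n^{1+c}d)$, any fixed $c>0$ |
| **This paper** | $\sigma/\sqrt\alpha$ | $\tilde O(d^2+d/\alpha)$ |

To our knowledge, [DKKLT21] and [DKKLT22] are the best previous results. Time $\tilde O(nd)$ was posed as the "ultimate goal" in [DKK20]. We know of no earlier algorithm that attains it with optimal error.

### New results

Say that a distribution $P$ on $\mathbb R^d$ **$(\alpha,\sigma)$-contains** $\mu$ if there is a distribution $Q$ such that

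$$\alpha Q\le P\ \text{ as measures},\qquad \mathbb E_Q(x-\mu)(x-\mu)^\top\preceq\sigma^2I .$$

Huber's model $P=\alpha Q+(1-\alpha)\mathcal O$ is an example. Another is the uniform distribution on any data set that has a suitable subset of relative size $\alpha$.

In our results, $\tilde O$ hides a factor $(\varepsilon^{-1}\log\frac{d}{\alpha\delta})^{O(1)}$. We count exact real operations and assume random access to the input.

**Theorem 1 (sample access).** Let $\alpha,\varepsilon,\delta\in(0,1/2]$ and $\sigma>0$ be given. There is an algorithm that draws $\tilde O(d+1/\alpha)$ samples from $P$ and outputs at most $(1+\varepsilon)/\alpha$ vectors. If $P$ $(\alpha,\sigma)$-contains $\mu$, then with probability at least $1-\delta$ one of these vectors is within $O(\sigma/(\varepsilon\sqrt\alpha))$ of $\mu$. The running time is

$$\tilde O(s+d/\alpha)\le \tilde O(d^2+d/\alpha),$$

where $s$ is the number of nonzero entries in the samples, given in sparse form.

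If a number $\tau\in[1,d]$ with $\mathbb E_Q\|x-\mu\|^2\le\tau\sigma^2$ is known, then $\tilde O(\tau+1/\alpha)$ samples suffice.

**Theorem 2 (the model of [CMY20]).** Let $\varepsilon,\delta\in(0,1/2]$ and $n\ge d/\alpha$. There is an algorithm that runs in time

$$\tilde O\big(\min\{\mathrm{nnz}(X),\,d^2\}+d/\alpha\big)$$

and outputs at most $(1+\varepsilon)/\alpha$ vectors. With probability at least $1-\delta-e^{-\varepsilon^2\alpha n/256}$, one of them is within $O(\varepsilon^{-3/2}\sigma/\sqrt\alpha)$ of $\mu$.

**Theorem 3 (lower bound).** Let $d\ge100$ and $K>0$, and let the inliers have law $N(\mu,I)$. Suppose an algorithm always reads at most $q$ entries of $X$ and outputs at most $e^{d/16}$ vectors. Suppose that, for every $\mu$ and every adversary, one of them is within $K/\sqrt\alpha$ of $\mu$ with probability at least $2/3$. Then $q\ge d^2/(120K^2)$.

Writing the list takes time $\Omega(d/\alpha)$. So, for dense vectors, the complexity of the problem is $\tilde\Theta(d^2+d/\alpha)$. The sample bound $\tilde O(d+1/\alpha)$ is also optimal up to logarithms (Section 8).

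For example, take $1/\alpha=\sqrt d$ and $n=d/\alpha$. The input has size $d^{2.5}$. The best previous time with optimal error was $\tilde O(d^3)$, and ours is $\tilde O(d^2)$.

Earlier papers quote $d/\alpha$ as the required sample size. Theorem 1 shows that, for error $O(\sigma/\sqrt\alpha)$, this is not needed when the outliers come from a fixed distribution. Against the adaptive adversary of Theorem 2 we keep the hypothesis $n\ge d/\alpha$, but we read only $\tilde O(d+1/\alpha)$ of the points. The powers of the logarithm in our bounds are large, and we have not optimized them.

### Method and credit

Put $k=1/\alpha$ and $\sigma=1$. The algorithm has three stages.

1. **Precondition.** We cut space into cells, keeping most inliers in one cell. After each cell is centered, the *pooled* second moment has polylogarithmic norm. Smooth functions of such matrices can then be applied using polylogarithmically many matrix-vector products.
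2. **Reduce the soft rank.** We reweight the centered points until only $O(k)$ eigenvalues of their second moment exceed a constant. We use Frank–Wolfe steps on a nonconvex spectral potential. The weights are *averages* of filters, so the loss of inliers does not accumulate over the steps.
3. **Average.** We cluster the points in a sketch of the large eigendirections and output cluster averages. We never compute those eigendirections.

The logarithmic losses of Stage 1 affect the running time but not the error. Every stage needs only a constant-factor approximation of a pooled second moment. No stage needs the empirical covariance of the inliers alone to concentrate, which is why $\tilde O(d+k)$ samples suffice.

Several ingredients come from earlier work.

- Projection onto $O(k)$ directions appears in [VW04, CMY20].
- Filtering with whitened scores until few large eigenvalues remain is the idea of the SIFT algorithm [DKKLT21], which uses $k$-PCA.
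- Splitting the data along sketched matrix functions comes from [DKKLT22].
- Epochs of matrix multiplicative weights follow [AK16, DHL19].
- Storing a few sketches and evaluating them on fresh samples follows [DKPP22].
- Randomly shifted grids and greedy selection of dense balls are standard.

## 2. Conventions and tools

In Sections 2–7 we rescale so that $\sigma=1$, and put $k=1/\alpha$. Take $\tau=d$ if no better bound is known. We assume $\varepsilon\le1/100$ and prove the list bound $k/(1-10\varepsilon)$. Replacing $\varepsilon$ by $\varepsilon/50$ then gives Theorem 1.

For a large absolute constant $C_0$, set

$$\ell=\Big\lceil C_0\ln\frac{dk}{\varepsilon\delta}\Big\rceil,\qquad \rho_0=\frac{\ell\sqrt\tau}{\varepsilon^2},\qquad D=4\rho_0,\qquad N=\big\lceil24\ell(D^2+k/\varepsilon^2)\big\rceil,$$

$$W=\frac{120\ell^3}{\varepsilon^2},\qquad \kappa=3000W^2,\qquad \lambda=\frac{15000}{\varepsilon}.$$

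For large $C_0$ we have $\log_2D^2\le\ell$ and $\ln(1+\kappa d)\le\ell$. A **batch** consists of $N$ fresh samples from $P$. Sets of sample points always mean sets of indices.

We apply concentration bounds only to fresh randomness. Conditional on the past, each application fails with probability at most $2de^{-\ell/16}$. We call such a failure **rare**. The proof involves $(dk\ell/\varepsilon)^{O(1)}$ rare events, with an exponent independent of $C_0$. So for large $C_0$, the probability that any of them occurs is at most $\varepsilon\delta$.

*All correctness statements below are made on the event that no rare event occurs.* All loops have fixed caps, so the bounds on time, samples and list size always hold.

### Concentration

**(JL)** Let $G\in\mathbb R^{\ell\times d}$ have independent $N(0,1/\ell)$ entries. Let $Z$ be a vector or matrix independent of $G$. Except with probability $2e^{-\ell/16}$,

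$$\tfrac12\|Z\|_F^2\le\|GZ\|_F^2\le2\|Z\|_F^2 .$$

This is the usual tail bound for weighted chi-square sums [LM00, Lemma 1]. The letter $G$ always denotes a fresh matrix of this kind.

**(Count)** Fix a family of disjoint sets and then draw a batch. Every set $C$ in the family with $P(C)\ge3\alpha/4$ receives at least $\frac23NP(C)\ge\alpha N/2$ points. Indeed, there are at most $2k$ such sets. By Chernoff's bound, each fails with probability at most $e^{-\alpha N/24}\le e^{-\ell}$.

**(Mat)** Let $y$ be a random vector with $\|y\|\le D$. Let $M=\mathbb E\,yy^\top$, and let $\widehat M$ be the average of $N$ independent copies of $yy^\top$. Then

$$\widehat M\preceq2M+I,\qquad M\preceq2\widehat M+I .$$

Indeed, $(M+I)^{-1/2}(yy^\top+I)(M+I)^{-1/2}$ is positive semidefinite, has mean $I$, and has norm at most $D^2+1$. By the matrix Chernoff bound [Tro12, Theorem 1.1], the average of $N$ copies lies between $I/2$ and $2I$, except with probability $2d\,e^{-N/(8(D^2+1))}$.

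### Sketching a matrix function

**Lemma 4.** Let $0\preceq B\preceq KI$. Let $\varphi:[0,K]\to(0,\infty)$ have an $L$-Lipschitz logarithm, with $KL\ge1$. Using $\ell\cdot\mathrm{poly}(KL)$ vector operations and products of $B$ with vectors, we can compute a random $S\in\mathbb R^{\ell\times d}$ with the following property. For each vector or matrix $Z$ independent of the randomness used,

$$\tfrac14\operatorname{Tr}(Z^\top\varphi(B)Z)\le\|SZ\|_F^2\le4\operatorname{Tr}(Z^\top\varphi(B)Z),\tag{1}$$

except with probability $2e^{-\ell/16}$. We call $S$ a **sketch of $\varphi(B)$**.

*Proof.* Let $\psi=\frac12\ln\varphi$. Its Bernstein polynomial $b$ of degree $p=\lceil7(KL)^2\rceil$ on $[0,K]$ satisfies $|b-\psi|\le KL/(4\sqrt p)\le0.1$. In particular $|b-\psi(0)|\le KL$.

A Taylor polynomial $E$ of degree $O(KL)$ approximates $\exp$ on $[-KL,KL]$ with relative error at most $0.1$. Hence the polynomial $r=e^{\psi(0)}E(b-\psi(0))$ satisfies $\varphi/2\le r^2\le2\varphi$ on $[0,K]$. Take $S=G\,r(B)$ and apply (JL) to $r(B)Z$. ∎

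### Random grids

For $S\in\mathbb R^{\ell\times d}$ and $\rho>0$, an **$(S,\rho)$-grid** partitions $\mathbb R^d$ into *boxes* according to the value of

$$\big\lfloor(\sqrt\ell/\rho)Sx+\omega\big\rfloor\in\mathbb Z^\ell,$$

where $\omega$ is uniform in $[0,1)^\ell$. If $S=0$, there is a single box.

Two points in one box satisfy $\|S(x-y)\|\le\rho$. By a union bound over coordinates, two fixed points are separated with probability at most

$$(\sqrt\ell/\rho)\|S(x-y)\|_1\le\ell\|S(x-y)\|/\rho .$$

The **loss** of a grid is the $Q$-mass outside the box containing $\mu$. We use two kinds of grid.

- A **coarse grid** is a $(G,\rho_0)$-grid. Since $\mathbb E_G\mathbb E_Q\|G(x-\mu)\|\le\sqrt\tau$, its expected loss is at most $\varepsilon^2$.
- A **fine grid for $S$** is an $(S,W\|S\|_F)$-grid. Since $\mathbb E_Q\|S(x-\mu)\|^2\le\|S\|_F^2$, its expected loss is at most $\ell/W$, for every $S$.

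### Selecting dense balls

**Lemma 5.** Given $p$ labelled points in $\mathbb R^\ell$, a radius $\rho$ and a threshold $\theta>0$, a procedure $\mathrm{Pack}(\rho,\theta)$ runs in time $O(\ell p\lceil\ell p/\theta\rceil)$. It returns disjoint sets, each consisting of at least $\theta$ points with a common label.

Suppose that at least $\theta$ points with label $a$ lie within $\rho$ of a point $y^*$. Then, except with probability $e^{-\ell}$, some returned set has label $a$ and lies within $7\rho$ of $y^*$.

*Proof.* Choose $\lceil\ell p/\theta\rceil$ independent uniformly random pivots among the points. For each pivot, form the set of points that have its label and lie within $2\rho$ of it. Return this set if it has size at least $\theta$ and is disjoint from all sets returned so far.

Except with probability $e^{-\ell}$, some pivot is one of the points in the hypothesis. Its set contains all of those points, so it intersects a returned set $U$, possibly itself. Then $U$ has label $a$, and every point of $U$ is within $4\rho+2\rho+\rho$ of $y^*$. ∎

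## 3. The case $k\ge D^2$

Draw $\ell$ independent coarse grids and one batch. For each box of each grid, call the set of batch points in that box *heavy* if it has at least $(1-2\varepsilon)\alpha N$ elements. Greedily select a maximal family of disjoint heavy sets, and output one point from each. The list has size at most $k/(1-2\varepsilon)$, and the time is $\tilde O(s+dk)$.

By Markov's inequality, some grid has loss at most $\varepsilon$, except with probability $\varepsilon^\ell$. In the first such grid, the box containing $\mu$ has $P$-mass at least $(1-\varepsilon)\alpha$. Since $\alpha N\ge24\ell/\varepsilon^2$, Chernoff's bound shows that this box gives a heavy set.

That set shares a point $y$ with some selected set. Let $y'$ be the output for the selected set. By (JL), applied to all differences among $\mu$ and the batch points,

$$\|y'-\mu\|\le\|y'-y\|+\|y-\mu\|\le2\sqrt2\,\rho_0\le D\le\sqrt k .$$

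This proves Theorem 1 when $k\ge D^2$. **From now on $k<D^2$.** In particular, $k$ and $N$ are both $\tilde O(d)$.

## 4. Stage 1: preconditioning

A **cell system** $\mathcal C$ is a finite family of disjoint sets, each of diameter at most $D$. We ignore cells of $P$-mass zero. Let $m_C=\mathbb E_P[x\mid x\in C]$, and define the pooled covariance

$$V(\mathcal C)=\sum_{C\in\mathcal C}\int_C(x-m_C)(x-m_C)^\top dP .$$

For every point $c$,

$$\int_C(x-c)(x-c)^\top dP=\int_C(x-m_C)(x-m_C)^\top dP+P(C)(c-m_C)(c-m_C)^\top.\tag{2}$$

So subdividing or discarding cells can only decrease $V$ in the semidefinite order.

**Procedure Center.** Draw a batch. Discard every cell that receives fewer than $\alpha N/2$ points. At most $2k$ cells survive. For each surviving cell $C$, let $c_C$ be the average of its batch points. Define the *residual*

$$z(x)=\begin{cases}x-c_C&\text{if $x$ lies in a surviving cell }C,\\0&\text{otherwise.}\end{cases}$$

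Note that $\|z(x)\|\le D$.

**Lemma 6.** Suppose Center turns $\mathcal C$ into $\mathcal C'$. Then every cell of mass at least $3\alpha/4$ survives, and

$$V(\mathcal C')\preceq\mathbb E_P\,zz^\top\preceq5V(\mathcal C)+2I .$$

*Proof.* The first claim is (Count). Put $e_C=c_C-m_C$. By (2),

$$\mathbb E_P\,zz^\top=V(\mathcal C')+\sum_{C\in\mathcal C'}P(C)e_Ce_C^\top,$$

which gives the lower bound.

Let $N_C$ be the number of batch points in $C$. Every surviving cell satisfies $P(C)\le2N_C/N$. If $P(C)\le\alpha$ this follows from survival, and otherwise it follows from (Count).

Put $y(x)=x-m_C$ for $x\in C\in\mathcal C$, and $y(x)=0$ elsewhere. Then $e_C$ is the average of $y$ over the batch points in $C$. Jensen's inequality and (Mat) give

$$\sum_{C\in\mathcal C'}P(C)e_Ce_C^\top\preceq\frac2N\sum_{x\in\text{batch}}y(x)y(x)^\top\preceq4V(\mathcal C)+2I .\qquad∎$$

**Procedure Epoch$(v)$.** Put $T=120\ell$ and $H_1=0$. For $t=1,\dots,T$:

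1. Compute a sketch $S_t$ of $e^{H_t}$. Subdivide all cells by one fine grid for $S_t$.
2. Run Center, obtaining a residual $z_t$.
3. Let $\widehat M_t$ be the average of $z_tz_t^\top$ over another batch. Put $H_{t+1}=H_t+\widehat M_t/(15v)$.

**Lemma 7.** If $v\ge260W^2$ and $V\preceq vI$ before Epoch$(v)$, then $V\preceq(v/2)I$ after it.

*Proof.* Let $M_t=\mathbb E_P\,z_tz_t^\top$. Lemma 6 and (Mat) give $\widehat M_t\preceq(10v+5)I\preceq15vI$. Thus $0\preceq H_t\preceq TI$, and Lemma 4 applies with $K=T$ and $L=1$.

Let $x$ belong to the batch of step 3, and $x'$ to the batch of step 2. Both batches are independent of $S_t$, so (1) applies to all the differences $x-x'$, as well as to $Z=I$. If $x$ and $x'$ lie in the same cell, then

$$(x-x')^\top e^{H_t}(x-x')\le4\|S_t(x-x')\|^2\le4W^2\|S_t\|_F^2\le16W^2\operatorname{Tr}e^{H_t}.$$

The vector $z_t(x)$ is either zero or an average of such differences. By convexity,

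$$\operatorname{Tr}(e^{H_t}\widehat M_t)\le16W^2\operatorname{Tr}e^{H_t}.$$

Now use the Golden–Thompson inequality $\operatorname{Tr}e^{H+A}\le\operatorname{Tr}(e^He^A)$, together with $e^A\preceq I+2A$ for $0\preceq A\preceq I$. They give

$$\operatorname{Tr}e^{H_{t+1}}\le\Big(1+\frac{32W^2}{15v}\Big)\operatorname{Tr}e^{H_t}.$$

Hence $\|H_{T+1}\|\le\ln d+32W^2T/(15v)$, and so

$$\Big\|\frac1T\sum_t\widehat M_t\Big\|\le\frac{15v\ln d}{T}+32W^2\le\frac v8+32W^2 .$$

By monotonicity, Lemma 6 and (Mat), the final pooled covariance satisfies $V\preceq M_t\preceq2\widehat M_t+I$ for every $t$. Averaging over $t$ gives $\|V\|\le v/4+65W^2\le v/2$. ∎

**Stage 1** consists of the following steps.

1. Draw a coarse grid and a batch. In every box with at least $\alpha N/2$ batch points, choose one of them as an *anchor* $a$. Form a cell by intersecting the box with the ball of radius $2\rho_0$ about $a$.
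2. Run Epoch$(v)$ for $v=D^2,D^2/2,D^2/4,\dots$, as long as $v\ge260W^2$.
3. Run Center once more, and let $z$ be the resulting residual.

**Proposition 8.** The matrix $M=\mathbb E_P\,zz^\top$ satisfies $2M+I\preceq\kappa I$. Outside an additional event of probability at most $\varepsilon$, some final cell $C^*$ has $Q(C^*)\ge1-3\varepsilon$.

*Proof.* The initial cells have diameter at most $D$, so initially $V\preceq D^2I$. By Lemma 7, $V\preceq260W^2I$ after step 2. Lemma 6 then gives $2M+I\preceq(2600W^2+5)I\preceq\kappa I$.

There are at most $\ell$ epochs, and hence at most $120\ell^2$ fine grids. The expected total loss of all grids is at most $\varepsilon^2+120\ell^3/W=2\varepsilon^2$. So the total loss is at most $2\varepsilon$ with probability at least $1-\varepsilon$. Assume that it is.

Let $\Gamma$ be the set of points within $\rho_0/2$ of $\mu$ that share a box with $\mu$ in every grid. By Markov's inequality,

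$$Q(\Gamma)\ge1-2\varepsilon-4\tau/\rho_0^2\ge1-3\varepsilon .$$

Therefore $P(\Gamma)\ge3\alpha/4$.

By (Count), the coarse box containing $\mu$ gets an anchor $a$. By (JL), $\|a-\mu\|\le\sqrt2\rho_0$. Since $\sqrt2+\frac12<2$, the cell of $a$ contains $\Gamma$. No later grid splits $\Gamma$, and by Lemma 6 the cell containing $\Gamma$ is never discarded. ∎

In the next two sections we assume that $C^*$ exists. The cells and the residual $z$ are now fixed. Put $\nu=\mu-c_{C^*}$, so that

$$z(x)=\nu+(x-\mu)\qquad\text{for }x\in C^*.\tag{3}$$

## 5. Stage 2: reducing the soft rank

For $w:\mathbb R^d\to[0,1]$, write $M_w=\mathbb E_P[w\,zz^\top]$. Call a pair $(w,B)$ **valid** if

$$\int_{C^*}w\,dQ\ge1-4\varepsilon,\qquad 0\preceq B\preceq\kappa I,\qquad M_w\preceq2B+I .$$

A convex combination of valid pairs is valid.

Suppose $u:\mathbb R^d\to\{0,1\}$ satisfies the first condition, and $B'$ is the average of $u\,zz^\top$ over a fresh batch. Then $(u,B')$ is valid, by (Mat) and the bound $2M_u+I\preceq2M+I\preceq\kappa I$.

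We will use the fact that, for $A\succ0$, the relation $yy^\top\preceq cA$ is equivalent to $y^\top A^{-1}y\le c$.

**Lemma 9.** If $(w,B)$ is valid, then $\nu^\top(I+B)^{-1}\nu\le5k$.

*Proof.* By (3), $\nu\nu^\top\preceq2zz^\top+2(x-\mu)(x-\mu)^\top$ on $C^*$. Integrate over $C^*$ against $w\,dQ$, and use $Q\le kP$:

$$(1-4\varepsilon)\nu\nu^\top\preceq2kM_w+2I\preceq4k(I+B).\qquad∎$$

### The potential

For $t\ge0$, define

$$h(t)=\min\{1,e^{\ell(t-\lambda)}\},\qquad g(t)=\frac{h(t)}{1+t},\qquad f(t)=\int_0^tg(r)\,dr .$$

Both $\ln h$ and $\ln g$ are $\ell$-Lipschitz. So for $0\preceq B\preceq\kappa I$, Lemma 4 sketches $h(B)$ and $g(B)$ using $\tilde O(1)$ matrix-vector products.

Define the **soft rank** $R(B)=\operatorname{Tr}h(B)$ and the **potential** $\Phi(B)=\operatorname{Tr}f(B)$. For $0\preceq B\preceq\kappa I$ we have

$$\operatorname{Tr}g(B)\le R(B)/\lambda+1,\tag{4}$$

$$\operatorname{Tr}(Bg(B))=R(B)-\operatorname{Tr}g(B),\tag{5}$$

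$$0\le\Phi(B)\le\kappa R(B)\le\kappa d,\tag{6}$$

$$I\preceq h(B)+(1+\lambda)(I+B)^{-1}.\tag{7}$$

Each is checked one eigenvalue $t$ at a time:

- For (4), $g(t)\le h(t)/\lambda$ if $t\ge\lambda-1$, and $g(t)\le e^{-\ell}\le1/d$ otherwise.
- For (5), $tg(t)=h(t)-g(t)$.
- For (6), $h$ is nondecreasing, so $f(t)\le th(t)$.
- For (7), the first term equals $1$ if $t\ge\lambda$, and the second is at least $1$ if $t\le\lambda$.

The next lemma bounds the second-order error of a step by $\operatorname{Tr}g(B)$ rather than by the dimension.

**Lemma 10.** Let $0\preceq B,B'\preceq\kappa I$. Put $\Delta=B'-B$ and $\eta=1/(\ell\kappa^2)$. Then

$$\Phi(B+\eta\Delta)\le\Phi(B)+\eta\big(\operatorname{Tr}(g(B)\Delta)+2\operatorname{Tr}g(B)\big).$$

*Proof.* Put $B_t=B+t\Delta$ for $0\le t\le\eta$, and note that $\|\Delta\|\le\kappa$. Since $f$ is continuously differentiable,

$$\frac{d}{dt}\Phi(B_t)=\operatorname{Tr}(g(B_t)\Delta).$$

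Let $(a_i,\xi_i)$ and $(b_j,\zeta_j)$ be orthonormal eigensystems of $B_t$ and $B$. Then

$$\xi_i^\top(g(B_t)-g(B))\zeta_j=(g(a_i)-g(b_j))\,\xi_i^\top\zeta_j,\qquad (a_i-b_j)\,\xi_i^\top\zeta_j=t\,\xi_i^\top\Delta\zeta_j .$$

Since $\ln g$ is $\ell$-Lipschitz, $|g(a)-g(b)|\le\ell|a-b|(g(a)+g(b))$. Therefore

$$\begin{aligned}\operatorname{Tr}\big((g(B_t)-g(B))\Delta\big)&\le\ell t\sum_{i,j}\big(g(a_i)+g(b_j)\big)(\xi_i^\top\Delta\zeta_j)^2\\&\le\ell t\kappa^2\big(\operatorname{Tr}g(B_t)+\operatorname{Tr}g(B)\big).\end{aligned}$$

By Weyl's inequality, the ordered eigenvalues of $B_t$ and $B$ differ by at most $t\kappa\le1/\ell$. Hence $\operatorname{Tr}g(B_t)\le e\operatorname{Tr}g(B)$, and the last display is at most $4\ell t\kappa^2\operatorname{Tr}g(B)$. Its integral over $[0,\eta]$ is $2\eta\operatorname{Tr}g(B)$. ∎

### The iteration

**Stage 2.** Start with $w\equiv1$, and let $B$ be the average of $zz^\top$ over a batch. Repeat the following at most $4\ell^2\kappa^3+1$ times.

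1. Let $\widehat R$ be the squared Frobenius norm of a sketch of $h(B)$. If $\widehat R\le4\lambda k$, stop.
2. Compute a sketch $S$ of $g(B)$, and define $u(x)=\mathbf 1\{\|Sz(x)\|^2\le\widehat R/64\}$.
3. Let $B'$ be the average of $u\,zz^\top$ over a fresh batch.
4. Replace $(w,B)$ by $(1-\eta)(w,B)+\eta(u,B')$, where $\eta=1/(\ell\kappa^2)$.

**Proposition 11.** Stage 2 stops in step 1 with a valid pair $(w,B)$ such that $R(B)\le16\lambda k$.

*Proof.* The initial pair is valid. Consider a round that starts with a valid pair, and write $R=R(B)$. By (1) with $Z=I$, we have $R/4\le\widehat R\le4R$. If the round stops, then $R\le16\lambda k$. Otherwise $R\ge\lambda k$, and (4) gives $\operatorname{Tr}g(B)\le2R/\lambda$.

*Validity is preserved.* We have $g(B)\preceq(I+B)^{-1}$. So (3) and Lemma 9 give

$$\int_{C^*}z^\top g(B)z\,dQ\le2\nu^\top g(B)\nu+2\operatorname{Tr}g(B)\le10k+\frac{4R}\lambda\le\frac{14R}\lambda .$$

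Apply (1) with $Z=(\int_{C^*}zz^\top dQ)^{1/2}$ to obtain $\int_{C^*}\|Sz\|^2dQ\le56R/\lambda$. The threshold in step 2 is at least $R/256$. By Markov's inequality,

$$Q(C^*\cap\{u=0\})\le\frac{56\cdot256}{\lambda}\le\varepsilon .$$

Thus $\int_{C^*}u\,dQ\ge1-4\varepsilon$. It follows that $(u,B')$ is valid, and hence so is the updated pair.

*The potential drops.* Apply (1) to the residuals of the fresh batch. Every batch point with $u(x)=1$ satisfies $z^\top g(B)z\le4\widehat R/64\le R/4$. Hence $\operatorname{Tr}(g(B)B')\le R/4$. By (5) and Lemma 10, the change in $\Phi$ is at most

$$\eta\Big(\frac R4-R+3\operatorname{Tr}g(B)\Big)\le\eta\Big(-\frac{3R}4+\frac{6R}{\lambda}\Big)\le-\frac{\eta R}2 .$$

By (6) and $R\ge1$, we have $1+\Phi\le2\kappa R$. So each round that does not stop multiplies $1+\Phi$ by at most $1-\eta/(4\kappa)$. Since $1\le1+\Phi\le1+\kappa d$ throughout, the number of such rounds is at most

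$$\frac{4\kappa}{\eta}\ln(1+\kappa d)\le4\ell^2\kappa^3 .\qquad∎$$

## 6. Stage 3: averaging

**Stage 3.** Put $\rho=\sqrt{64\lambda k/\varepsilon}$ and $\theta=(1-6\varepsilon)\alpha N$.

1. Compute a fresh sketch $S$ of $h(B)$, and draw a batch.
2. Independently *keep* each batch point $x$ that lies in a cell, with probability $w(x)$.
3. Run $\mathrm{Pack}(\rho,\theta)$ on the vectors $Sx$ of the kept points, labelled by their cells.
4. For each returned set $U$, output the average $\bar x_U\in\mathbb R^d$ of its original points.

**Proposition 12.** Stage 3 outputs at most $k/(1-6\varepsilon)$ vectors. One of them is within $r_0=O(\sqrt k/\varepsilon)$ of $\mu$, where $r_0^2=196\rho^2+26(1+\lambda)k$.

*Proof.* The returned sets are disjoint and have size at least $\theta$. This gives the bound on the list size.

We have $\mathbb E_Q\|S(x-\mu)\|^2\le\|S\|_F^2\le4R(B)\le64\lambda k$. Hence $Q(\|S(x-\mu)\|>\rho)\le\varepsilon$. By validity and $P\ge\alpha Q$, each batch point has probability at least $(1-5\varepsilon)\alpha$ of being kept, lying in $C^*$, and satisfying $\|S(x-\mu)\|\le\rho$. By Chernoff's bound, at least $\theta$ points have all three properties.

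Lemma 5 now gives a returned set $U$ with label $C^*$, all of whose points satisfy $\|S(x-\mu)\|\le7\rho$. Put $y=\bar x_U-\mu$. We bound the two terms that arise from (7).

*Large eigendirections.* Apply (1) to $x-\mu$ for every batch point $x$. Each $x\in U$ then satisfies $(x-\mu)^\top h(B)(x-\mu)\le196\rho^2$. By convexity,

$$y^\top h(B)y\le196\rho^2 .$$

*Small eigendirections.* By (Mat) and validity,

$$\frac1N\sum_{x\text{ kept}}z(x)z(x)^\top\preceq2M_w+I\preceq4(I+B).$$

Let $\bar z_U$ be the average of $z$ over $U$. Since $N/|U|\le2k$, Jensen's inequality gives $\bar z_U\bar z_U^\top\preceq8k(I+B)$. By (3), $y=\bar z_U-\nu$. Together with Lemma 9, this gives

$$y^\top(I+B)^{-1}y\le2(8k+5k)=26k .$$

By (7), $\|y\|^2\le196\rho^2+26(1+\lambda)k=r_0^2$. ∎

## 7. Proofs of Theorems 1 and 2

### Proof of Theorem 1

**Amplification.** One run of Stages 1–3 produces a candidate within $r_0$ of $\mu$ with probability at least $1-2\varepsilon$. This accounts for both Proposition 8 and the rare events.

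Perform $J=\lceil2\ell/\varepsilon\rceil$ independent runs. By Chernoff's bound, at least $(1-4\varepsilon)J$ of them succeed, except with probability $e^{-2\varepsilon J/3}\le e^{-\ell}$.

Pool all the candidates, give them a common label, and map them by a fresh $G$. Run $\mathrm{Pack}(\sqrt2r_0,(1-4\varepsilon)J)$, and output one original candidate from each returned set. The list has size at most

$$\frac{Jk/(1-6\varepsilon)}{(1-4\varepsilon)J}\le\frac k{1-10\varepsilon}.$$

Apply (JL) to the differences between the candidates and $\mu$. The images of the successful candidates lie within $\sqrt2r_0$ of $G\mu$. By Lemma 5 and (JL) again, some output is within $14r_0$ of $\mu$. The amplified algorithm fails only through rare events, so its failure probability is at most $\delta$.

**Samples.** There are $\tilde O(1)$ rounds in total, and each draws $O(1)$ batches. Each batch has size $N=\tilde O(\tau+k)$.

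**Time.** We store $\tilde O(1)$ batches, $\tilde O(1)$ sketches and grid shifts, and $\tilde O(k)$ anchors and centers. No $d\times d$ matrix is ever formed. Cells are represented implicitly by tuples of box indices. Recall that $k$ and $N$ are $\tilde O(d)$.

- *Locating a sample $x$.* Apply the stored sketches to $x$, and look up its box indices in a search tree. Test the anchor condition using $\|x-a\|^2=\|x\|^2-2\langle x,a\rangle+\|a\|^2$. This costs $\tilde O(1+\mathrm{nnz}(x))$.
- *Evaluating $u(x)$ and $w(x)$.* We have $Sz(x)=Sx-Sc_C$, and all the vectors $Sc_C$ can be precomputed in time $\tilde O(dk)$. The function $w$ is a convex combination of $\tilde O(1)$ filters. So an evaluation also costs $\tilde O(1+\mathrm{nnz}(x))$.
- *Computing sketches.* Each $H_t$ and each $B$ is a weighted sum of $\tilde O(N)$ matrices $(x-c)(x-c)^\top$, where $x$ is a sample and $c$ is a stored center. To multiply by a vector, first take its inner products with all samples and centers. Then form one linear combination of the samples and centers. This costs $\tilde O(s+N+dk)$. By Lemma 4, only $\tilde O(1)$ such products are needed in total.
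- *Remaining steps.* All averages cost $\tilde O(s+dk)$. The calls to Pack cost $\tilde O(Nk+k^2)=\tilde O(dk)$. Mapping the pooled candidates by $G$ costs $\tilde O(dk)$.

The total time is $\tilde O(s+dk)$. ∎

### Proof of Theorem 2

We use [CSV17, Proposition B.1], which states the following. Take $m$ independent samples from a distribution with mean $\mu$ and covariance at most $\sigma^2I$, and let $\beta\in(0,1)$. Except with probability $e^{-\beta^2m/16}$, some set $A$ of at least $(1-\beta)m$ of the samples satisfies

$$\frac1{|A|}\sum_{x\in A}(x-\mu)(x-\mu)^\top\preceq\frac{4\sigma^2}\beta\Big(1+\frac d{(1-\beta)m}\Big)I .$$

Apply this with $m=\alpha n\ge d$ and $\beta=\varepsilon/4$. The right side is at most $(48\sigma^2/\varepsilon)I$.

Now condition on the entire data set, including the adversary's points. Let $P$ be uniform on $X$, and let $Q$ be uniform on $A$. Then $P$ $(\alpha',\sigma')$-contains $\mu$, with

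$$\alpha'=(1-\varepsilon/4)\alpha,\qquad \sigma'=\sigma\sqrt{48/\varepsilon}.$$

We sample from $P$ by choosing uniformly random rows of $X$. Theorem 1, with parameters $\alpha',\sigma',\varepsilon/4,\delta$, gives the claimed error. The list has size at most $(1+\varepsilon/4)/\alpha'\le(1+\varepsilon)/\alpha$.

If a row is drawn several times, compute its inner products once, and merge its coefficients in each linear combination. Then $s$ may be replaced by the number of nonzero entries in the *distinct* sampled rows. That number is at most $\mathrm{nnz}(X)$, and also at most $\tilde O(d^2+d/\alpha)$. ∎

After the set $A$ is obtained, the proof uses neither independence nor $n\ge d/\alpha$. The same running time therefore holds for any data set in which some $\alpha$ fraction of the points has second moment at most $\sigma^2I$ about $\mu$.

## 8. The lower bound

### Proof of Theorem 3

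Put $m=\lfloor1/\alpha\rfloor\ge1/(2\alpha)$ and $\gamma=2K/\sqrt{\alpha d}$. Choose $\mu_1,\dots,\mu_m$ independently and uniformly from $\{\pm\gamma\}^d$. Let $X$ consist of $m$ blocks of $\alpha n$ rows, where block $j$ is drawn from $N(\mu_j,I)$. Any remaining rows are zero.

Every block is a legitimate set of inliers. So for every $j$, the following event $\mathcal E_j$ has probability at least $2/3$: the list contains a point within $K/\sqrt\alpha=\gamma\sqrt d/2$ of $\mu_j$.

Fix a block $j$ in which the expected number of entries read is at most $q/m$. Let $\mathbb P$ be the joint law of the means, the algorithm's coins and its transcript. Let $\mathbb P_0$ be the corresponding law when block $j$ is instead drawn from $N(0,I)$.

By the chain rule for relative entropy, each newly read entry of block $j$ contributes $\gamma^2/2$, and all other reads contribute zero. Hence

$$\mathrm{KL}(\mathbb P\,\|\,\mathbb P_0)\le\frac{\gamma^2q}{2m}\le\frac{4K^2q}d .$$

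Under $\mathbb P_0$, the list is independent of $\mu_j$. A fixed vector can be within $\gamma\sqrt d/2$ of $\mu_j$ only if their signs differ in at most $d/4$ coordinates. By Hoeffding's inequality, this has probability at most $e^{-d/8}$. A union bound over the list gives $\mathbb P_0(\mathcal E_j)\le e^{-d/16}$.

By data processing,

$$\mathrm{KL}(\mathbb P\,\|\,\mathbb P_0)\ge\mathbb P(\mathcal E_j)\ln\frac1{\mathbb P_0(\mathcal E_j)}-\ln2\ge\frac d{24}-\ln2\ge\frac d{30}.$$

Combining the two bounds gives $q\ge d^2/(120K^2)$. ∎

### Consequences

Consider algorithms with error $O(\sigma/\sqrt\alpha)$ and list size $O(1/\alpha)$.

*Time.* On an instance with $m$ widely separated blocks, the list must have expected size at least $2m/3$. Writing it as dense vectors takes time $\Omega(d/\alpha)$. This is already $\Omega(d^2+d/\alpha)$ when $d=O(1/\alpha)$. For larger $d$, the list size is below $e^{d/16}$, and Theorem 3 supplies the term $\Omega(d^2)$.

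*Samples.* A sample from $\frac1m\sum_jN(\mu_j,I)$ can be simulated, for large $n$, by reading one unused row of a random block in the instance above. So the same proof shows that $\Omega(d)$ samples are needed in Theorem 1 whenever Theorem 3 applies. Also, $\Omega(1/\alpha)$ samples are needed to see any inlier with constant probability. Together these give $\Omega(d+1/\alpha)$.
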